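\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\C{\mathbf C}\def\F{\mathbf F}
\def\A{\mathcal A}\def\H{\mathsf H}
\def\End{\operatorname{End}}\def\Hom{\operatorname{Hom}}
\def\Aut{\operatorname{Aut}}\def\Gal{\operatorname{Gal}}
\def\GL{\operatorname{GL}}\def\SL{\operatorname{SL}}\def\Sp{\operatorname{Sp}}
\let\eps\varepsilon

\title[CM points and Hecke orbits]{Equidistribution of CM points and Hecke orbits on $p$-adic Siegel varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Zhang conjectured that the Galois orbits of a strict sequence of CM points equidistribute in a complex Shimura variety. We prove a $p$-adic analogue for the moduli space of principally polarized abelian varieties of any dimension. The points are assumed to be nondegenerate and to have endomorphism ring split at~$p$, and the limit is the Dirac measure at the Gauss point of the Berkovich space. No Riemann hypothesis and no condition at a second prime is needed. We also prove the $p$-adic analogue of the theorem of Clozel, Oh and Ullmo for the prime-to-$p$ Hecke translates of any point with ordinary reduction.
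\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $g\geq2$ be an integer and let $p$ be a prime number. Let $\A$ be the coarse moduli scheme over~$\Z$ of principally polarized abelian varieties of dimension~$g$, and let $\A^*$ be its minimal compactification~\cite{FC}. We fix an embedding of~$\overline\Q$ in~$\C_p$ and write $k$ for the residue field of~$\C_p$.

Let $X$ be the Berkovich space of $\A^*\otimes\C_p$, see~\cite{Be}. It is compact, and it has a unique point~$\xi$, the \emph{Gauss point}, that reduces to the generic point of~$\A^*_k$. The Dirac measure~$\delta_\xi$ is the probability measure that Chambert-Loir's construction~\cite{CL} attaches to the Hodge bundle. It is therefore the counterpart at~$p$ of the invariant volume on~$\A(\C)$.

For $x\in\A(\overline\Q)$, let $\mu_x$ be the uniform probability measure on the $\Gal(\overline\Q/\Q)$-orbit of~$x$, regarded as a measure on~$X$. A sequence $(x_n)$ is \emph{generic} if every proper subvariety of~$\A_{\overline\Q}$ contains only finitely many of its terms. It is \emph{strict} if this holds for every proper special subvariety.

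Zhang~\cite{Zh} conjectured that the Galois orbits of a strict sequence of CM points equidistribute in~$\A(\C)$. For $g=1$ this is essentially Duke's theorem~\cite{Du}. Khayutin~\cite{Kh} has treated products of modular curves, assuming splitting at two fixed primes and the absence of exceptional zeros. The corresponding statement for Hecke translates is a theorem of Clozel, Oh and Ullmo~\cite{COU}. At a finite place one is led to the following question. \emph{Do the Galois orbits of a strict sequence of CM points with ordinary reduction converge to~$\delta_\xi$? Do the Hecke translates of a point with ordinary reduction?}

Theorem~\ref{thm:cm} answers the first question positively, in every dimension, for nondegenerate CM points whose endomorphism ring is maximal at~$p$. For such points, all conjugates have ordinary reduction exactly when $p$ splits completely in that ring. Theorem~\ref{thm:hecke} answers the second question positively for every sequence of prime-to-$p$ Hecke operators whose degrees tend to infinity. We do not treat degenerate CM types or non-ordinary reduction, and we prove nothing new at the archimedean place.

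Already for $g=1$ the heights of these points tend to infinity, so the equidistribution theorems for small points do not apply. As in~\cite[\S3]{CL}, it suffices to show that the tube over each proper closed subset of the special fibre is negligible. If one is not, the reductions concentrate at the generic point of a proper subvariety. A split prime makes a lattice act on the orbits by isogenies, as in Linnik's method~\cite{Li}, so this subvariety returns to itself under many correspondences. We deduce that its monodromy is maximal and that it is stable under all correspondences at that prime. The passage from recurrence to stability by way of monodromy goes back to Edixhoven and Yafaev~\cite{EY} in characteristic zero. For CM points the split prime is~$p$ itself. The correspondences are then inseparable, and we need D'Addezio's parabolicity theorem~\cite{DA2}, as well as a density theorem for $p$-power isogeny orbits (Proposition~\ref{prop:dense}), which we deduce from Chai's theorem~\cite{Ch}.

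The earlier equidistribution results of this kind that we know of concern curves. Herrero, Menares and Rivera-Letelier~\cite{HMR} treat CM points and Hecke orbits on the modular curve, see also Goren and Kassaei~\cite{GK}, and Disegni~\cite{Di} treats CM points on Shimura curves. In higher dimension, the closest results concern Zariski closures modulo~$p$. Chai~\cite{Ch} proved that ordinary Hecke orbits are dense. Edixhoven and Richard~\cite{ER} proved, under the generalized Riemann hypothesis, a mod~$p$ form of the Andr\'e--Oort conjecture for a product of two modular curves.

\section{Construction of correspondences}

Abelian varieties will be principally polarized, of dimension~$g$, and their endomorphisms are taken over an algebraically closed field. We write $\End^0(A)=\End(A)\otimes\Q$ and denote the Rosati involution by~$\dagger$. Let $U\subset\A_{\F_p}$ be the ordinary locus, and let $A_y$ be the abelian variety corresponding to a geometric point~$y$. Members of a finite family of points are always counted with multiplicity.

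\subsection{The Gauss point}
The scheme $\A^*_k$ is irreducible and $U_k$ is dense in it~\cite{FC}. Moreover, $\A$ is smooth over~$\Z$ along the dense open subset where the only automorphisms are~$\pm1$. The existence and uniqueness of~$\xi$ thus follow from~\cite[2.4.4]{Be}. The next lemma is a special case of the one in~\cite[\S3]{CL} on measures for which small tubes are negligible.

\begin{lemma}\label{lem:tubes}
Consider a sequence of nonempty finite families of points of~$\A(\C_p)$ with good ordinary reduction. Suppose that, for each closed subset $Z\subsetneq U_k$, the proportion of members reducing into~$Z$ tends to~$0$. Then the uniform measures on these families converge weakly to~$\delta_\xi$.
\end{lemma}
\begin{proof}
The preimage in~$X$ of a closed subset of~$\A^*_k$ under the reduction map is open. The preimages of the proper closed subsets cover $X\setminus\{\xi\}$. By compactness, the complement of an open neighbourhood of~$\xi$ lies in one of them, so its mass tends to~$0$.
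\end{proof}

\subsection{Lattices}\label{ss:lattices}
Let $A$ be an ordinary abelian variety over an algebraically closed field~$K$ of characteristic~$p$, and let $v$ be any prime. Put
\[ \Lambda_v(A)=\varprojlim A[v^n](K),\qquad V_v(A)=\Lambda_v(A)\otimes\Q_v. \]
If $v\neq p$, the space $V_v$ is symplectic of dimension~$2g$, and we put $G_v=\Sp(V_v)$ and $\Theta_v=\Z^g$. The space $V_p$ has dimension~$g$, and we put $G_p=\SL(V_p)$ and $\Theta_p=\{a\in\Z^g:\sum a_i=0\}$. In both cases $G_v$ and~$\Theta_v$ have the same rank.

A lattice $\Lambda'$ is \emph{in position} $a\in\Theta_v$ if it is the image of~$\Lambda_v$ under
\[ \operatorname{diag}(v^{a_1},\dots,v^{a_g},v^{-a_1},\dots,v^{-a_g})\quad(v\neq p),\qquad
\operatorname{diag}(p^{a_1},\dots,p^{a_g})\quad(v=p), \]
in some basis of~$\Lambda_v$, symplectic if $v\neq p$. As $a$ varies, these lattices make up the orbit $G_v(\Q_v)\Lambda_v$.

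A \emph{$v$-isometry} $A'\to A$ is an element of $\Hom(A',A)[1/v]$ that has an inverse in $\Hom(A,A')[1/v]$ and pulls back the polarization of~$A$ to that of~$A'$. For each lattice $\Lambda'$ of the above orbit there is a $v$-isometry $A_{\Lambda'}\to A$ taking $\Lambda_v(A_{\Lambda'})$ to~$\Lambda'$, and it is unique up to isomorphism. For $v=p$, this holds because $A[p^\infty]$ is canonically the product of its \'etale part and of the dual of that part.

Let $T_a$ be the correspondence on~$U$ sending $A$ to the $A_{\Lambda'}$ with $\Lambda'$ in position~$a$. The prime~$v$ is understood to be part of the datum~$a$. The pairs $(A,\Lambda')$ form a finite \'etale cover of the ordinary moduli stack. The splitting of~$A[p^\infty]$ exists over any perfect base. After perfection, the map $(A,\Lambda')\mapsto(A_{\Lambda'},\Lambda_v(A))$ therefore identifies the covers attached to~$a$ and to~$-a$, and both projections of~$T_a$ become finite \'etale.

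Consequently $T_a$ acts on subsets of $U\times B$, for any $\F_p$-scheme~$B$, and this action commutes with closure. It sends a point~$z$ to a finite set of points whose residue fields have the same transcendence degree as that of~$z$. Its transpose is~$T_{-a}$, and correspondences at distinct primes commute.

A subset is \emph{$v$-stable} if every $T_a$, $a\in\Theta_v$, maps it into itself. The \emph{$v$-orbit} of $y\in U(k)$ is the $v$-stable set $\bigcup_{a\in\Theta_v}T_a(y)$.

\begin{theorem}[Chai~\cite{Ch}]\label{thm:chai}
For every prime $\ell\neq p$ and every $y\in U(k)$, the $\ell$-orbit of~$y$ is Zariski dense in~$U_k$.
\end{theorem}

It does not matter here whether one allows isogenies that multiply the polarization by a power of~$\ell$. Doing so only adds the image of the orbit under one finite correspondence.

\subsection{Endomorphisms}\label{ss:end}
For an abelian variety~$A$ in any characteristic, put
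\[ \rho(A)=\inf\{\operatorname{tr}(\varphi\varphi^\dagger):\varphi\in\End(A)\setminus\Z\}, \]
the trace being taken on an $\ell$-adic Tate module. Thus $\rho(A)=\infty$ exactly when $\End(A)=\Z$. We also regard $\rho$ as a function on the points of~$\A$, or of any base change of~$\A$. Endomorphism rings inject under specialization, so $\rho$ does not increase under specialization.

For fixed~$R$, the endomorphisms with $\operatorname{tr}(\varphi\varphi^\dagger)\leq R$ are parametrized by a stack finite over the moduli stack. The subset $\{\rho\leq R\}$ of~$\A(\C)$ is therefore a finite union of proper special subvarieties.

\begin{lemma}\label{lem:units}
Let $y\in U(k)$. For infinitely many primes $\ell\neq p$ there is an integer $e\geq1$ with the following property. For every $a\in e\Theta_\ell$ there is an $\ell$-isometry $\gamma\colon A_y\to A_y$ such that $\gamma^m\Lambda_\ell$ is in position~$ma$ for all $m\geq 1$. In particular $y\in T_a(y)$.
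\end{lemma}
\begin{proof}
Let $E$ be a maximal commutative $\dagger$-stable subalgebra of~$\End^0(A_y)$. It is semisimple since $\dagger$ is positive. It is its own centralizer, because the centralizer is spanned by symmetric and antisymmetric elements. By Tate's theorem~\cite{Ta}, $\dim E=2g$.

Put $\mathcal O=E\cap\End(A_y)$ and take $\ell\neq p$ with $\mathcal O\otimes\Z_\ell\simeq\Z_\ell^{2g}$. Then $\Lambda_\ell$ has a symplectic basis of eigenvectors for~$\mathcal O$. These correspond to the primes $\mathfrak l_1,\dots,\mathfrak l_g,\mathfrak l_1^\dagger,\dots,\mathfrak l_g^\dagger$ of~$\mathcal O$ above~$\ell$, which are invertible. Let $e$ be the order of $\operatorname{Pic}(\mathcal O)$ and let $\beta_i$ generate~$\mathfrak l_i^e$. Then $\gamma=\prod_i(\beta_i/\beta_i^\dagger)^{a_i/e}$ has the required property.
\end{proof}

\subsection{Monodromy}

\begin{proposition}\label{prop:irred}
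Let $A$ be an ordinary abelian variety over a finitely generated field~$F$ of characteristic~$p$, with $\End(A)=\Z$. Let $v$ be any prime, and let $M$ be the identity component of the Zariski closure of the image of the absolute Galois group of~$F$ in~$\GL(V_v)$. Then $M$ acts absolutely irreducibly on~$V_v$. In particular $M$ is reductive, and its derived group acts absolutely irreducibly.
\end{proposition}
\begin{proof}
Let $v=\ell\neq p$. By the theorem of Zarhin and Mori (see~\cite{Za}), the Galois module~$V_\ell$ is semisimple with commutant~$\Q_\ell$ over every finite extension of~$F$. This proves the assertion.

Now let $v=p$. Spread $A$ out to an ordinary abelian scheme over a smooth, geometrically connected variety~$S$ over a finite field. The quotient of~$\pi_1(S)$ by the geometric fundamental group is abelian. By the first case, the identity component of the geometric $\ell$-adic monodromy group therefore acts absolutely irreducibly.

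The first crystalline cohomology of the abelian scheme is an overconvergent $F$-isocrystal~\cite{Et}. Let $V$ be its fibre at a closed point and let $V_0\subset V$ be the unit-root part. Let $H\subset\GL(V)$ be the identity component of the monodromy group of the underlying overconvergent isocrystal. We use three results.
\begin{enumerate}
\item After extension of scalars, the pair $(H,V)$ is isomorphic to its $\ell$-adic analogue~\cite{DA1}. So $H$ is semisimple and $V$ is absolutely irreducible.
\item The stabilizer $P$ of~$V_0$ in~$H$ is a parabolic subgroup. It is the identity component of the monodromy group of the underlying convergent isocrystal \cite[Theorem~1.1.1]{DA2}.
\item After extension of scalars, the image of~$P$ in~$\GL(V_0)$ is the identity component of the geometric monodromy group of the dual of~$V_p$ \cite[\S3]{Cr}. This representation is semisimple \cite[Theorem~1.1.2]{DA2}.
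\end{enumerate}
By~(3), the unipotent radical of~$P$ fixes~$V_0$ pointwise. By~(1), (2) and highest weight theory, the vectors of~$V$ fixed by this radical form an absolutely irreducible representation of~$P$. Hence $V_0$ is that representation. So the identity component of the geometric monodromy group acts absolutely irreducibly on~$V_p$, and it is contained in~$M$.
\end{proof}

\section{Recurrence}

The following proposition is the main step. Its conclusion implies that the closure of~$z$ is $v$-stable.

\begin{proposition}\label{prop:rigid}
Let $F_0$ be a finitely generated field of characteristic~$p$, let $z$ be a point of the scheme~$U_{F_0}$ with $\rho(z)=\infty$, and let $v$ be a prime. Suppose there is a finite set $\Sigma\subset U_{F_0}$ such that, for every $a\in\Theta_v$, the set $T_{ma}(z)$ meets~$\Sigma$ for infinitely many $m\geq1$. Then $T_a(z)=\{z\}$ for every $a\in\Theta_v$.
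\end{proposition}
\begin{proof}
Let $K$ be an algebraic closure of the residue field of~$z$, and let $A$ be the corresponding abelian variety over~$K$. We write $\Lambda$, $V$, $G$ for $\Lambda_v(A)$, $V_v(A)$, $G_v$.

\emph{a) A group of symmetries.}
Let $\Gamma\subset\GL(V)$ be the group of all composites
\[ V_v(A)\xrightarrow{\ \sigma\ }V_v(A^\sigma)\xrightarrow{\ \iota\ }V_v(A), \]
where $\sigma\in\Aut(K/F_0)$ and $\iota\colon A^\sigma\to A$ is a $v$-isometry. For $\Lambda'\in G(\Q_v)\Lambda$, the variety $A_{\Lambda'}$ lies over a point of~$U_{F_0}$, and $K$ is algebraic over the residue field of that point. Two such varieties therefore lie over the same point exactly when they are conjugate under~$\Aut(K/F_0)$. In terms of lattices,
\begin{equation}\label{eq:orbit}
A_{\Lambda'}\text{ and }A_{\Lambda''}\text{ lie over the same point}\iff\Lambda''\in\Gamma\Lambda'.
\end{equation}
It thus suffices to prove that $\Gamma$ contains~$G(\Q_v)$.

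Choose a finitely generated field of definition~$F$ for~$A$, with $F_0\subset F\subset K$ and $K$ algebraic over~$F$. Let $\Pi\subset\Gamma$ be the image of~$\Aut(K/F)$, and let $M$ be the identity component of its Zariski closure. For $\gamma=\iota\sigma$ as above, there is a finitely generated subfield of~$K$ that contains $F$ and~$\sigma(F)$ and over which $\iota$ is defined. It is finite over both $F$ and~$\sigma(F)$, so $\gamma\Pi\gamma^{-1}$ and~$\Pi$ are commensurable. Hence $\Gamma$ normalizes~$M$ and its derived group $H\subset G$.

By Proposition~\ref{prop:irred}, $H$ is semisimple and acts absolutely irreducibly. Its normalizer~$N$ in~$\GL(V)$ therefore has identity component~$\mathbf G_{\mathrm m}H$, and $\Q_v^\times H(\Q_v)$ has finite index in~$N(\Q_v)$.

\emph{b) We have $H=G$.}
Let $S$ be a maximal split torus of~$H$. The Cartan decomposition of~$H(\Q_v)$ gives a compact set $C\subset\GL(V)$ such that every element of~$N(\Q_v)$ with unit determinant lies in $C\,S(\Q_v)\,C$. Consider the vector of valuations of the elementary divisors of such an element. It lies within a bounded distance of a fixed finite union~$\mathcal L$ of linear subspaces of dimension~$\dim S$. These subspaces are given by the weights of~$S$ on~$V$, taken in all possible orders.

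By~\eqref{eq:orbit}, the lattices $\Lambda'\in G(\Q_v)\Lambda$ for which $A_{\Lambda'}$ lies over~$\Sigma$ have the form~$\gamma\Lambda_j$. Here $\Lambda_j$ runs through a finite subset of $G(\Q_v)\Lambda$, and $\gamma\in\Gamma$ has unit determinant. Their elementary divisors relative to~$\Lambda$ thus stay within a bounded distance of~$\mathcal L$ as well. By hypothesis they include lattices in position~$ma$ for arbitrarily large~$m$. Dividing by~$m$, we find that $\mathcal L$ contains $(a,-a)$ if $v\neq p$, and contains~$a$ if $v=p$. As $a\in\Theta_v$ is arbitrary, $S$ is a maximal torus of~$G$.

The weights of~$S$ on~$V$ then have multiplicity one, and the roots of~$G$ are exactly the differences of two distinct weights. Call two weights equivalent if they are equal or differ by a root of~$H$. This is an equivalence relation, because the roots of~$H$ form a closed symmetric subsystem. Each class spans an $H$-stable subspace, so there is only one class. Hence $H=G$.

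\emph{c) Conclusion.}
The Lie algebra of~$M$ is the algebraic envelope of that of~$\Pi$, so the two have the same derived algebra. Therefore $\Pi_0=\Pi\cap G(\Q_v)$ is open in~$G(\Q_v)$, and it spans~$\End(V)$ linearly. The elements~$\gamma$ found in~\emph b) for some $a\neq0$ have $\|\gamma\|\,\|\gamma^{-1}\|$ unbounded, so the union of the groups $\gamma\Pi_0\gamma^{-1}$ is unbounded. Thus $\Gamma\cap G(\Q_v)$ is an unbounded open subgroup of~$G(\Q_v)$. By a theorem of Tits~\cite{Pr}, every proper open subgroup of $\SL_g(\Q_v)$ or $\Sp_{2g}(\Q_v)$ is bounded. Hence $\Gamma\supset G(\Q_v)$.
\end{proof}

\begin{definition}
A \emph{$v$-packet of exponent~$e$} is a nonempty finite family $(y_i)_{i\in I}$ of points of~$U(k)$ with the following property. For every $a\in e\Theta_v$ there is a permutation~$t$ of~$I$ such that $y_{t^m(i)}\in T_{ma}(y_i)$ for all $i\in I$ and $m\geq1$.

A \emph{bounded family} is a closed subset $\mathcal Z\subset U\times B$, with $B$ of finite type over~$\F_p$, such that $\mathcal Z_b\neq U_k$ for all $b\in B(k)$. A sequence of finite families of points of~$U(k)$ is \emph{diffuse} if, for every bounded family~$\mathcal Z$ and every sequence $b_n\in B(k)$, the proportion of members of the $n$-th family lying in~$\mathcal Z_{b_n}$ tends to~$0$.
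\end{definition}

A diffuse sequence satisfies the condition of Lemma~\ref{lem:tubes}.

\begin{theorem}\label{thm:packets}
Let $v$ be a prime, and let $(y_i)_{i\in I_n}$ be a sequence of $v$-packets with a common exponent~$e$. Assume that
\begin{enumerate}
\item for every~$R$, the proportion of $i\in I_n$ with $\rho(y_i)\leq R$ tends to~$0$;
\item the $v$-orbit of each~$y_i$ is Zariski dense in~$U_k$.
\end{enumerate}
Then the sequence is diffuse.
\end{theorem}

The proof takes limits of measures on a Noetherian space, a device used in algebraic dynamics by Gignac~\cite{Gi} and Xie~\cite{Xi}.

\begin{proof}
Suppose the conclusion fails for $\mathcal Z$ and~$(b_n)$. Let $\nu_n$ be the image of the uniform measure on~$I_n$ under $i\mapsto(y_i,b_n)$, a measure on the set of points of the scheme $U\times B$. This set is countable, and it is compact and metrizable for the constructible topology. After passing to a subsequence, there is a probability measure~$\nu$ with $\nu(\mathcal Z)>0$ such that $\nu_n(C)\to\nu(C)$ for every constructible set~$C$. By countability, some point $z\in\mathcal Z$ has mass $c>0$.

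Let $Y\subset\mathcal Z$ be the closure of~$z$. We have $\rho\leq\rho(z)$ on~$Y$ and $\lim\nu_n(Y)\geq c$. So $\rho(z)=\infty$ by~(1).

Let $a\in e\Theta_v$ and choose an integer $r>1/c$. We claim that $z\in T_{ma}(z)$ for some~$m$ with $1\leq m\leq r$. Suppose not. For these~$m$, the components of the closed set $T_{ma}(Y)$ have the same dimension as~$Y$ and differ from~$Y$. The constructible set
\[ Y^\circ=Y\setminus\bigcup_{m=1}^rT_{ma}(Y) \]
then contains~$z$. Let $J_n$ be the set of $i\in I_n$ with $(y_i,b_n)\in Y^\circ$, and let $t$ be the permutation of~$I_n$ attached to~$a$. The sets $J_n,t(J_n),\dots,t^r(J_n)$ are pairwise disjoint. Hence $\nu_n(Y^\circ)\leq1/(r+1)$, which contradicts $\nu(Y^\circ)\geq c$.

Applying the claim to the multiples of~$ea$, we see that for every $a\in\Theta_v$ there are infinitely many~$m$ with $z\in T_{ma}(z)$. Let $F_0$ be the residue field of the image of~$z$ in~$B$. Proposition~\ref{prop:rigid}, with $\Sigma=\{z\}$, shows that $Y$ is $v$-stable. But $Y$ contains some point $(y_i,b_n)$. Then $\mathcal Z_{b_n}$ contains the $v$-orbit of~$y_i$, contrary to~(2).
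\end{proof}

\section{Equidistribution: the case of CM points}

Let $x\in\A(\overline\Q)$ be a CM point and put $A=A_x$. We call $x$ \emph{nondegenerate} if the Mumford--Tate torus of~$A$ has the largest possible dimension, namely $g+1$. In that case $E=\End^0(A)$ is a CM algebra of dimension~$2g$. If $\Phi\subset\Hom(E,\overline\Q)$ is the CM type, the indicator functions of the Galois conjugates of~$\Phi$ span the space of functions~$n$ for which $n(\phi)+n(\phi\circ\dagger)$ is constant. We say that $x$ is \emph{split at~$p$} if $\End(A)\otimes\Z_p\simeq\Z_p^{2g}$. Both properties, and the value~$\rho(x)$, are invariant under Galois conjugation.

\begin{theorem}\label{thm:cm}
Let $(x_n)$ be a sequence of nondegenerate CM points of~$\A(\overline\Q)$ that are split at~$p$. The following conditions are equivalent.
\begin{enumerate}
\item[(i)] The sequence is generic.
\item[(ii)] The sequence is strict.
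\item[(iii)] $\rho(x_n)\to\infty$.
\item[(iv)] The reductions of the Galois orbits of the~$x_n$ form a diffuse sequence in~$U(k)$.
\item[(v)] The measures $\mu_{x_n}$ converge weakly to~$\delta_\xi$ on~$X$.
\end{enumerate}
\end{theorem}

The equivalence of (i) and~(ii) is a case of the Andr\'e--Oort conjecture for~$\A$, proved by Tsimerman~\cite{Ts}. We do not use that theorem.

The splitting of~$p$ in~$E$ is forced by~(iv). By the Shimura--Taniyama formula, a conjugate of~$A$ has ordinary reduction exactly when its CM type is stable under the decomposition group at~$p$. The conjugates of~$\Phi$ separate the embeddings of~$E$, and there are at most~$2^g$ of them. So if $p$ does not split completely in~$E$, a proportion at least~$2^{-g}$ of the conjugates of~$A$ have non-ordinary reduction.

\begin{example}
Suppose that $\End^0(A_{x_n})$ is a field~$E_n$ of degree~$2g$ whose normal closure has Galois group $\{\pm1\}^g\rtimes\mathfrak S_g$. Then $x_n$ is nondegenerate, and the only subfields of~$E_n$ are $\Q$, $E_n$ and the maximal real subfield~$E_n^+$. There are only finitely many algebraic integers of bounded degree with bounded conjugates. Hence (iii) holds as soon as the fields~$E_n^+$ are pairwise non-isomorphic.
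\end{example}

\begin{example}
Fix a closed subset $Z\subsetneq U_k$ and $\eps>0$. Consider the nondegenerate CM points, split at~$p$, for which a proportion at least~$\eps$ of the conjugates reduce into~$Z$. By the theorem, $\rho$ is bounded on them, so they lie in a finite union of proper special subvarieties. For $g\geq4$ this applies to the closure of the locus of ordinary Jacobians.
\end{example}

The proof consists in checking the hypotheses of Theorem~\ref{thm:packets} for $v=p$. In the next two lemmas, $x$ is nondegenerate and split at~$p$, and $y$ is its reduction.

\begin{lemma}\label{lem:red}
The point $y$ is ordinary and $\End(A_y)=\End(A_x)$. No element of $E\setminus\Q$ acts on~$V_p(A_y)$ as a scalar.
\end{lemma}
\begin{proof}
The variety $A_x$ has good reduction. Its $p$-divisible group over the ring of integers of~$\C_p$ is a product of $2g$ groups of height one, indexed by the embeddings of~$E$. Those indexed by~$\Phi$ are multiplicative and the others are \'etale. So $A_y$ is ordinary and $A_x$ is its canonical lift. By the Serre--Tate theory~\cite{Me}, the two have the same endomorphisms.

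Suppose $b\in E$ acts on~$V_p(A_y)$ as a scalar, that is, the $g$ embeddings outside~$\Phi$ agree on~$b$. Every simple factor of~$E$ has such an embedding, so $\Q[b]$ is a field, say of degree~$d$. Each embedding of~$\Q[b]$ has $2g/d$ extensions to~$E$, hence $d\leq2$. If $d=2$, then $\Phi$ is the set of extensions of one embedding of~$\Q[b]$. It then has only two Galois conjugates, which is impossible since $g+1>2$.
\end{proof}

\begin{lemma}\label{lem:galois}
The reductions of the Galois conjugates of~$x$ form a $p$-packet whose exponent depends only on~$g$.
\end{lemma}
\begin{proof}
Let $L\subset\overline\Q$ be the field generated by the images of~$E$, and let $N_\Phi$ be the reflex norm from~$L$ to~$E$. The prime~$p$ splits completely in~$L$. The Galois orbit of~$x$ is a disjoint union of orbits under $\Gal(\overline\Q/L)$, and it suffices to treat each of them, for instance that of~$x$. Its members~$A'$ carry an action of~$E$ of type~$\Phi$.

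Let $\sigma\in\Gal(\overline\Q/L)$ correspond to a finite id\`ele~$s$ of~$L$ under the suitably normalized Artin map. By the main theorem of complex multiplication~\cite[\S4]{De}, there is an $E$-linear quasi-isogeny $A'^\sigma\to A'$ that respects the polarizations up to a positive rational factor and maps the adelic Tate module of~$A'^\sigma$ onto $N_\Phi(s)$ times that of~$A'$.

Take $s\in(L\otimes\Q_p)^\times$. The valuations of~$N_\Phi(s)$ form a vector in~$\Z^{2g}$, indexed by the embeddings of~$E$. As $s$ varies, this vector runs through the group generated by the indicator functions of the conjugates of~$\Phi$. By nondegeneracy, that group has finite index in the group of integer vectors~$n$ with $n(\phi)+n(\phi\circ\dagger)$ constant. There are finitely many subsets of~$\{0,1\}^{2g}$, so the index divides an integer~$e$ depending only on~$g$.

Let $\phi_1,\dots,\phi_g$ be the embeddings outside~$\Phi$ and let $a\in e\Theta_p$. Choose $s$ so that $N_\Phi(s)$ has valuation~$a_i$ at~$\phi_i$ and~$-a_i$ at~$\phi_i\circ\dagger$. Then $N_\Phi(s)N_\Phi(s)^\dagger$ is a unit, so the rational factor is~$1$. For every $m\geq1$, the quasi-isogeny $A'^{\sigma^m}\to A'$ thus reduces to a $p$-isometry whose lattice is in position~$ma$. The action of~$\sigma$ is the required permutation.
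\end{proof}

It remains to find a substitute at~$p$ for Theorem~\ref{thm:chai}. Some hypothesis is needed, since the $p$-orbit of the $g$-th power of an ordinary elliptic curve over~$k$ is finite.

\begin{proposition}\label{prop:dense}
Let $y\in U(k)$. Assume that $E=\End^0(A_y)$ is commutative and that no element of $E\setminus\Q$ acts on~$V_p(A_y)$ as a scalar. Then the $p$-orbit of~$y$ is Zariski dense in~$U_k$.
\end{proposition}
\begin{proof}
Let $W$ be the closure of the orbit; it is $p$-stable. Regard it as a closed subset of~$U_{F_0}$, where $F_0$ is a finite field over which $y$ and all components of~$W$ are defined. Let $\Sigma$ be the set of generic points of the components of maximal dimension. This finite set is $p$-stable too. Fix $z\in\Sigma$, let $A$ be the corresponding abelian variety over an algebraic closure of the residue field, and put $D=\End^0(A)$.

We first show that $D=\Q$. The point~$z$ specializes to a point of the orbit of~$y$. This embeds $D$ in~$E$, compatibly with the actions on~$V_p$, so $D$ is commutative. The varieties $A_{\gamma\Lambda_p}$, for $\gamma\in\SL(V_p)$, all lie over~$\Sigma$. Their endomorphism rings therefore fall into finitely many isomorphism classes, and so have bounded index in the maximal order of~$D$. Hence each $b\in D$ has a nonzero integer multiple that preserves all the lattices~$\gamma\Lambda_p$. The conjugates of~$b$ under~$\SL(V_p)$ then form a bounded set, which forces $b$ to act as a scalar. By assumption $b\in\Q$. Thus $\rho(z)=\infty$.

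Take $\ell$ and~$e$ as in Lemma~\ref{lem:units}, and let $a\in e\Theta_\ell$. The set $T_{-a}(W)$ is closed and contains~$y$. It is $p$-stable, because correspondences at~$\ell$ and at~$p$ commute. It therefore contains~$W$, which means in particular that $T_a(z)$ meets~$W$. By comparing dimensions, $T_a(z)$ meets~$\Sigma$. Proposition~\ref{prop:rigid}, applied with $v=\ell$, shows that the closure of~$z$ is $\ell$-stable. By Theorem~\ref{thm:chai} this closure is all of~$U_{F_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cm}]
Clearly (i) implies~(ii), and (ii) implies~(iii) by~\S\ref{ss:end}.

Assume~(iii). By Lemma~\ref{lem:galois}, the reductions of the Galois orbits are $p$-packets with a common exponent. By Lemma~\ref{lem:red}, the function~$\rho$ takes the constant value~$\rho(x_n)$ on the $n$-th packet. By the same lemma and Proposition~\ref{prop:dense}, all members have dense $p$-orbits. Theorem~\ref{thm:packets} gives~(iv), and Lemma~\ref{lem:tubes} shows that (iv) implies~(v).

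Finally, suppose that (i) fails. Then infinitely many Galois orbits lie in a proper closed subset of~$\A^*_\Q$. Its analytification is closed in~$X$ and does not contain~$\xi$, so (v) fails.
\end{proof}

\section{Equidistribution: the case of Hecke orbits}

A \emph{type}~$\tau$ consists of an integer $N\geq1$ prime to~$p$ and an orbit of $\Sp_{2g}(\Z/N)$ on the set of maximal isotropic subgroups of~$(\Z/N)^{2g}$. Its degree $\deg\tau$ is the cardinality of the orbit. For a geometric point~$x$ of characteristic $0$ or~$p$, let $\H_\tau(x)$ be the family of the principally polarized quotients~$A_x/C$, where $C\subset A_x[N]$ has type~$\tau$. These are the usual prime-to-$p$ Hecke operators attached to double cosets.

For a prime~$\ell$, the Chinese remainder theorem decomposes~$\tau$ into an $\ell$-part~$\tau_\ell$ and a prime-to-$\ell$ part~$\tau^\ell$. The family $\H_\tau(x)$ is the union of the families $\H_{\tau_\ell}(x')$ for $x'\in\H_{\tau^\ell}(x)$.

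\begin{theorem}\label{thm:hecke}
Let $x\in\A(\C_p)$ have good ordinary reduction, and let $(\tau_n)$ be a sequence of types with $\deg\tau_n\to\infty$. Then the uniform measures on the families $\H_{\tau_n}(x)$ converge weakly to~$\delta_\xi$ on~$X$.
\end{theorem}

Theorem~\ref{thm:packets} will apply to the prime-to-$\ell$ parts, for a suitable prime~$\ell$. The following lemma deals with the $\ell$-parts. The use of Frobenius in its proof comes from the argument of Hochster and Huneke~\cite{HH} comparing symbolic and ordinary powers.

\begin{lemma}\label{lem:mult}
Let $Z\subsetneq U_k$ be closed and let $\eps>0$. For a type~$\tau$, let $Y_\tau$ be the set of $y\in U(k)$ such that at least $\eps\deg\tau$ members of~$\H_\tau(y)$ lie in~$Z$. There is a bounded family~$\mathcal Z$ such that every~$Y_\tau$ is contained in a fibre of~$\mathcal Z$.
\end{lemma}
\begin{proof}
Put $d=g(g+1)/2$. The Hodge bundle is ample on the minimal compactification of the moduli space over~$k$ \cite[V.2]{FC}. We can therefore choose Siegel modular forms $f,f_0,\dots,f_d$ over~$k$, of level one and of the same weight~$w$, such that $f\neq0$ vanishes on~$Z$ and $\pi=(f_0:\dots:f_d)$ is a finite, generically \'etale morphism from this compactification to~$\mathbf P^d$. The ring~$\mathcal R$ of forms of weight divisible by~$w$ is a domain, finite over the polynomial ring $k[f_0,\dots,f_d]$. Let $r$ be its rank. Let $Z_0\subsetneq U_k$ be a closed subset outside which the map from the moduli stack to~$\mathbf P^d$ is \'etale.

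Isogenies of degree prime to~$p$ identify Hodge bundles. Hence
\[ f_\tau(A)=\prod_{C\text{ of type }\tau}f(A/C) \]
is a modular form of weight $w\deg\tau$. Locally on the moduli stack, each factor is the pullback of~$f$ by an \'etale map. So $f_\tau$ is nonzero, and it vanishes to order at least $\eps\deg\tau$ at each point of~$Y_\tau$. Its norm $Q\in k[f_0,\dots,f_d]$ is a nonzero homogeneous polynomial of degree $r\deg\tau$, divisible by~$f_\tau$ in~$\mathcal R$. Therefore $Q$ has multiplicity at least $\eps\deg\tau$ at~$\pi(y)$, for every $y\in Y_\tau\setminus Z_0$.

Let $q$ be the largest power of~$p$ with $(d+1)q\leq\eps\deg\tau$, or $q=1$ if there is none. In both cases $\deg\tau\leq pq(d+1)/\eps$. There is a unique expression
\[ Q=\sum_{0\leq j_0,\dots,j_d<q}f_0^{j_0}\cdots f_d^{j_d}\,Q_j^{\,q}, \]
and the $Q_j$ are homogeneous of degree at most $rp(d+1)/\eps$.

Let $y\in Y_\tau\setminus Z_0$, and let $\mathfrak m$ be the maximal ideal of a nonzero point of~$k^{d+1}$ above~$\pi(y)$. Since $\mathfrak m$ has $d+1$ generators, the multiplicity bound puts $Q$ in the ideal generated by the $q$-th powers of the elements of~$\mathfrak m$. By uniqueness of the expression, every~$Q_j$ lies in~$\mathfrak m$. Some~$Q_j$ is nonzero. So $Y_\tau$ is contained in the union of~$Z_0$ and the preimage under~$\pi$ of a hypersurface of degree at most $rp(d+1)/\eps$. These unions form a bounded family.
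\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hecke}]
Let $y$ be the reduction of~$x$ and put $A=A_y$. The family $\H_\tau(x)$ reduces to~$\H_\tau(y)$. Choose two primes $\ell_1,\ell_2$ as in Lemma~\ref{lem:units}. We have $\deg\tau\leq\deg\tau^{\ell_1}\deg\tau^{\ell_2}$ for every type~$\tau$. After dividing the sequence in two, we may therefore assume that $\deg\tau_n^\ell\to\infty$ for one of these primes~$\ell$.

The families $\H_{\tau_n^\ell}(y)$ are $\ell$-packets whose exponent is the integer~$e$ of Lemma~\ref{lem:units}. Indeed, let $a\in e\Theta_\ell$ and let $\gamma$ be the $\ell$-isometry given by that lemma. It acts symplectically on the torsion of~$A$ of order prime to~$\ell p$, so it permutes the subgroups~$C$ of type~$\tau_n^\ell$. Its $m$-th power induces an $\ell$-isometry $A/\gamma^{-m}C\to A/C$ whose lattice is in position~$ma$. So $C\mapsto\gamma^{-1}C$ is the required permutation.

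Let $\widetilde A$ be the canonical lift of~$A$. It has complex multiplication, so we may regard it as a complex abelian variety. The quotient $\widetilde A/C$ is the canonical lift of~$A/C$, hence $\rho(\widetilde A/C)=\rho(A/C)$. The Hecke translates of a fixed point of~$\A(\C)$ equidistribute for the invariant volume when the degree tends to infinity~\cite{COU,EO}. Since the closed set $\{\rho\leq R\}$ has volume zero, hypothesis~(1) of Theorem~\ref{thm:packets} holds. Hypothesis~(2) is Theorem~\ref{thm:chai}. The sequence $\H_{\tau_n^\ell}(y)$ is thus diffuse.

Now fix a closed subset $Z\subsetneq U_k$ and $\eps>0$. By Lemma~\ref{lem:mult}, applied to the $\ell$-part of~$\tau_n$, the proportion of members of $\H_{\tau_n^\ell}(y)$ that lie in~$Y_{(\tau_n)_\ell}$ tends to~$0$. The proportion of members of $\H_{\tau_n}(y)$ that lie in~$Z$ is therefore at most $\eps+o(1)$. As $\eps$ is arbitrary, Lemma~\ref{lem:tubes} completes the proof.
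\end{proof}

\end{document}
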